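\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\af}{\mathfrak{a}}
\newcommand{\h}{\mathbf{h}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\aug}{\mathrm{aug}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\MCG}{\mathrm{MCG}}
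\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Coordinates on the augmented Hitchin moduli space]{Coordinates on the Augmented Moduli Space of Hitchin Representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n$, we augment the space of positive (Hitchin) representations of a finite type surface group into $\PGL(n,\R)$ by the limits that arise when a multi-curve is pinched. We give explicit coordinates which show that, modulo Dehn twists, every stratum has a neighborhood that is a cell. For $n=3$ this is the theorem of Loftin and Zhang on convex real projective structures. We then prove that the augmented moduli space is homeomorphic, as a stratified orbifold, to the bundle of regular differentials of degrees $3,\dots,n$ over the Deligne-Mumford compactification.
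\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix $n\geq2$ and a connected oriented surface $S$ of genus $g$ with $s$ punctures, where $2g-2+s>0$. Write $\Hc(S)$ for the space of conjugacy classes of positive representations $\pi_1(S)\to\PGL(n,\R)$ in the sense of Fock-Goncharov \cite{FG}. For closed $S$ this is the Hitchin component \cite{Hit,Lab}. It parameterizes hyperbolic structures if $n=2$ and convex $\mathbb{RP}^2$ structures if $n=3$. This article is about families in $\Hc(S)$ that degenerate along a multi-curve $\D$ and converge on each component of $S\setminus\D$.

The model is the augmented Teichm\"uller space $\T(S)^{\aug}$. Its quotient by the mapping class group $\MCG(S)$ is the Deligne-Mumford compactification $\Mb$. Modulo the group $G_\D$ generated by the Dehn twists along $\D$, the length and twist of a curve in $\D$ become polar coordinates on a plane, whose origin corresponds to a node \cite{HK}. For $n=3$, Loftin \cite{Lof} constructed an augmented space, and identified its quotient by $\MCG(S)$ with the bundle of regular cubic differentials over $\Mb$. Loftin-Zhang \cite[Theorem 1.1]{LZ} found explicit coordinates in which a neighborhood of the $\D$-stratum, modulo $G_\D$, is a cell of dimension $16g-16+8s$. They suggested that their description could help in the study of Hitchin representations in higher rank.

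For general $n$, Fock-Goncharov \cite{FG} defined a partial completion of their spaces. Canary \cite{Can} discusses an augmentation in which pinched curves must become unipotent, which for $n=3$ is smaller than that of \cite{Lof}. To our knowledge, no augmentation that is an orbifold modulo $\MCG(S)$ was known for $\PGL(n,\R)$ with $n\geq4$.

We construct one. At each pinched curve and each puncture we record a \emph{residue}, which is an unordered $n$-tuple $z$ of complex numbers with $\sum z_i=\sum z_i^2=0$. The real parts are the logarithms of the eigenvalues of the holonomy. The imaginary parts give the direction in the symmetric space in which the far side of the curve has escaped. The resulting space $\Hc(S)^{\aug}$ and its topology involve no choices (see Section \ref{sec:aug}). It has one stratum for each multi-curve. For $n=2$ it is $\T(S)^{\aug}$, and for $n=3$ it is the space of \cite{Lof,LZ} (see Proposition \ref{prop:three}). Our first result extends the theorem of Loftin-Zhang to every $n$ (also see Theorem \ref{thm:main}).

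\begin{thm}\label{thm:A}
Let $\D$ be a multi-curve with $m$ components, and let $V_\D$ be the union of the strata of $\Hc(S)^{\aug}$ indexed by subsets of $\D$. Then $V_\D$ is open and $G_\D$-invariant, and there is an explicit homeomorphism from $V_\D/G_\D$ onto
\[(\R^{n-1}\times\R_+^{n-1})^{3g-3+s-m}\times(\C^{n-1})^m\times(\C^{n-2})^s\times\R^{(n-1)(n-2)(2g-2+s)}.\]
Thus $V_\D/G_\D$ is a cell of dimension $(n^2-1)(2g-2)+(n^2+n-4)s$. Moreover, $\Hc(S)^{\aug}/\MCG(S)$ is a Hausdorff, locally linear orbifold.
\end{thm}

For $n=3$, a bulge parameter can only tend to $+\infty$ or $-\infty$. For larger $n$ there is a sphere of directions, and the twist parameters interact with the rates at which eigenvalues collide. We handle this by encoding all the length and twist parameters of a curve in one Jacobi matrix, on which the Dehn twist acts as the time one map of the Toda flow. The coordinates at the node are read off from the characteristic polynomial of this matrix after an imaginary diagonal perturbation.

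The coordinates also allow us to determine the global topology. Let $\K$ be the total space of the orbifold vector bundle over $\Mb$ whose fiber is the sum of the spaces of regular $k$-differentials for $3\le k\le n$.

\begin{thm}\label{thm:B}
There is an orbifold homeomorphism $\K\to\Hc(S)^{\aug}/\MCG(S)$. It preserves the topological type of the pinched multi-curve, and maps the zero section onto the Fuchsian locus $\Mb$.
\end{thm}

For $n=3$ this is due to Loftin \cite{Lof}, whose homeomorphism comes from affine spheres and is canonical. Ours depends on choices. The canonical candidate, defined by minimal surfaces, is in general not injective when $n\geq4$, by Sagman-Smillie \cite{SS}.

We use several earlier ideas. The pants and gluing parameters come from \cite{FG,BD,Zha}, and the solution of the Toda lattice from Moser \cite{Mos}. Relations between Dehn twists and Toda systems appear in quantum higher Teichm\"uller theory \cite{Yam,ScS}. Our residues are modeled on Simpson's filtered local systems \cite{Sim}. We also need convexity and domination properties of length functions. Results of this kind are in \cite{BBFS} for $n=2$, in \cite{Tho} for $n=3$, and in \cite{BG,Gup} for all $n$, where Gupta proves that Hilbert and translation lengths are convex in Bonahon-Dreyer coordinates. We prove the variants that we use. The topological tools are due to Brown \cite{Bro}, Siebenmann \cite{Sie} and Lerman \cite{Ler}.

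Section \ref{sec:aug} defines $\Hc(S)^{\aug}$. Section \ref{sec:neck} constructs the coordinates at one curve. Theorem \ref{thm:A} is proved in Section \ref{sec:coord}, and Theorem \ref{thm:B} in Section \ref{sec:diff}. The Appendix contains the proof of Theorem \ref{thm:length}, on length functions.

\section{Positive representations and their degenerations}\label{sec:aug}

\subsection{Positive representations}
Let $\af$ be the space of traceless real diagonal matrices, and let $\af^+=\{x_1\ge\dots\ge x_n\}$. On symmetric matrices we use the inner product $\langle x,y\rangle=\tr(xy)$. Put $\alpha_i=E_{ii}-E_{i+1,i+1}$ and $\iota(x)=(-x_n,\dots,-x_1)$, and define $\h\in\af$ by $\langle\alpha_i,\h\rangle=1$ for all $i$. For $k\in\PGL(n,\R)$, let $\lambda(k)\in\af^+$ list the logarithms of the moduli of the eigenvalues of a lift with determinant $\pm1$.

The letter $\Sigma$ denotes a connected oriented finite type surface of negative Euler characteristic. Suppose that $\Sigma$ has punctures, and orient the loops around them so that $\Sigma$ is on the left. A \emph{framing} of a representation is a choice of invariant complete flag at each puncture. It gives a flag at each vertex of a lifted ideal triangulation. A framed representation is \emph{positive} if the triple ratios and double ratios of these flags are positive. Let $\X(\Sigma)$ be the space of positive framed representations, and $\Hc(\Sigma)$ the space of underlying representations, both up to conjugation. If $\Sigma$ is closed, $\X(\Sigma)=\Hc(\Sigma)$ is the Hitchin component.

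A positive representation is \emph{Fuchsian} if it factors through the irreducible representation of $\PGL(2,\R)$. Those of finite area form the Teichm\"uller space $\T(\Sigma)\subset\Hc(\Sigma)$. We collect some known facts from \cite[\S\S6, 7, 9]{FG}; see also \cite{BD,Zha}.

\begin{thm}[Fock-Goncharov]\label{thm:FG}\
\begin{enumerate}
\item If $\Sigma$ has punctures, the logarithms of the ratios make $\X(\Sigma)$ a vector space of dimension $(n^2-1)|\chi(\Sigma)|$. Changes of triangulation are real-analytic. At a puncture $d$, the logarithms of the eigenvalues, ordered by the flag, define a linear map $\ell_d:\X(\Sigma)\to\af$. These maps are jointly surjective. The projection $\X(\Sigma)\to\Hc(\Sigma)$ is finite-to-one, and identifies $\Hc(\Sigma)$ with the cone on which all $\ell_d$ lie in $\af^+$.
\item Positive representations are absolutely irreducible, and the flags at distinct vertices are in general position. Every element has positive eigenvalues, which are distinct if the element is non-trivial and non-peripheral.
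\item Positive representations restrict to positive representations on the components of the complement of a multi-curve $\D$. Restriction makes $\Hc(\Sigma)$ a principal $\af^\D$-bundle over the set of tuples whose holonomies on the two sides of each $c\in\D$ are conjugate and have distinct eigenvalues. The factor of $c$ acts by conjugating one side by positive diagonal matrices in an eigenbasis of the holonomy of $c$.
\end{enumerate}
\end{thm}

Let $\gamma$ be peripheral, and let $A=\log\rho(\gamma)$ be the traceless logarithm with real spectrum. Take the flag at a vertex not fixed by $\gamma$. By general position, its line is spanned by a cyclic vector of $A$, and its hyperplane is the kernel of a cyclic covector. In particular, $A$ has one Jordan block for each eigenvalue.

The \emph{length} of a closed loop $\delta$ is $L_\rho(\delta)=\langle\h,\lambda(\rho(\delta))\rangle$. On $\T(\Sigma)$ it is a fixed multiple of the hyperbolic length. A \emph{curve} is a primitive free homotopy class, realized as a geodesic for an auxiliary hyperbolic metric with geodesic boundary. A \emph{filling system} $\nu$ is a finite positive combination of non-peripheral curves whose complement consists of discs and peripheral annuli. We extend $L_\rho$ linearly. The next theorem is proved in the Appendix, which is independent of the intervening sections.

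\begin{thm}\label{thm:length}
Let $\rho\in\Hc(\Sigma)$.
\begin{enumerate}
\item If a loop $\delta$ is a concatenation of arcs of curves $\delta_1,\dots,\delta_k$, each at most one period long, then $L_\rho(\delta)\le2\sum L_\rho(\delta_i)$.
\item The length of a filling system is a proper function on $\Hc(\Sigma)$.
\item Suppose $\rho\notin\T(\Sigma)$, and let $\Gamma$ be a finite set of non-peripheral curves. Then some $X\in\T(\Sigma)$ has $L_X<L_\rho$ on $\Gamma$. Also, there is a vector in $T_\rho\X(\Sigma)$ along which the length of each curve in $\Gamma$ has negative derivative, and each $\ell_d$ has derivative $-\ell_d(\rho)$.
\item If $X\in\T(\Sigma)$ and $L_\rho\le L_X$ on all curves, then $\rho=X$.
\end{enumerate}
\end{thm}

\subsection{The augmented deformation space}
A \emph{multi-curve} $\D$ is a possibly empty set of disjoint, distinct, non-peripheral simple curves in $S$. Let $Y_\D\subset\prod\X(\Sigma)$, where $\Sigma$ runs over the components of $S\setminus\D$, be the manifold defined by $\ell_{d'}=\iota\ell_d$ whenever $d$ and $d'$ are the two sides of a curve in $\D$. Let $Y^+_\D$ be its intersection with $\prod\Hc(\Sigma)$.

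Let $\Rc$ be the space of unordered $n$-tuples $z$ of complex numbers with $\sum z_i=\sum z_i^2=0$. The power sums of degrees $3,\dots,n$ identify $\Rc$ with $\C^{n-2}$. Write $\re z\in\af^+$ for the real parts in decreasing order. Note that $\sum(\im z_i)^2=|\re z|^2$.

\begin{definition}
A point $\mu$ of the \emph{$\D$-stratum} consists of a point $x\in Y^+_\D$ and a \emph{residue} $z_d\in\Rc$ at each puncture $d$ of $S\setminus\D$. We require that $\re z_d=\ell_d(x)$, and that $z_{d'}=-z_d$ for the two sides of each curve in $\D$. The curves in $\D$ are said to be \emph{pinched}. The \emph{augmented deformation space} $\Hc(S)^{\aug}$ is the union of all the strata.
\end{definition}

For an oriented $c\in\D$, we write $\ell_c$ and $z_c$ for the data on its left. Restriction defines a map $x:V_\D\to Y_\D^+$. We set $L_\mu(\delta)=\infty$ if $\delta$ crosses a pinched curve. The points whose components all lie in Teichm\"uller spaces have zero residues, and form $\T(S)^{\aug}$.

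\subsection{The topology on the augmented deformation space}\label{sec:top}
Let $o$ be the base point of the symmetric space $\PGL(n,\R)/\mathrm{PO}(n)$. A point at infinity is the end $\xi_B$ of a ray $e^{tB}o$, where $B$ is symmetric and traceless and $|B|=1$. Equivalently, it is the weighted flag whose subspace of weight $y$ is the sum of the eigenspaces of $B$ with eigenvalue at least $y$. Suppose that $A$ has a cyclic vector and spectrum $\ell=\re z$, where $0\neq z\in\Rc$. Define the point at infinity $\xi(A,z)$ by the subspaces
\[\ker\prod_{\im z_i\geq y|\ell|}(A-\re z_i),\qquad y\in\R.\]
An $A$-invariant subspace is determined by the spectrum of $A$ on it. Hence, if $A$ preserves the flag of $\xi_B$, then
\begin{equation}\label{eq:xi}
\xi_B=\xi(A,z)\iff\spec(A+\I|\ell|B)=z.
\end{equation}

Let $\gamma\in\pi_1(S)$ represent the oriented curve $c\in\D$. Let $\Gamma_L$ and $\Gamma_R$ be the stabilizers of the lifted components of $S\setminus\D$ on the left and right of its axis. Suppose that $\mu^j\in V_\D$, that $c$ is not pinched in $\mu^j$, and that $x(\mu^j)$ converges. Choose representatives $\rho^j$ of the component containing $c$, and $b_j\in\PGL(n,\R)$, so that $\rho^j|_{\Gamma_L}$ and $b_j^{-1}\rho^jb_j|_{\Gamma_R}$ converge to representatives of the limit. Put $A_j=\log\rho^j(\gamma)$ and $A=\lim A_j$.

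\begin{definition}\label{def:top}
A sequence $\mu^j$ \emph{converges} to a point $\mu$ of the $\D$-stratum if it eventually lies in $V_\D$ and the following hold.
\begin{enumerate}
\item $x(\mu^j)\to x(\mu)$, and $z_d(\mu^j)\to z_d(\mu)$ at each puncture $d$ of $S$.
\item Let $c\in\D$, with either orientation, have $z_c(\mu)\ne0$. Along the indices for which $c$ is pinched, $z_c(\mu^j)\to z_c(\mu)$. Along the others, there are $t_j\in\R$ with $e^{t_jA_j}b_j\,o\to\xi(A,z_c(\mu))$.
\end{enumerate}
A set is \emph{open} if every sequence converging to one of its points eventually lies in it.
\end{definition}

By irreducibility, $\rho^j$ and $b_j$ are unique up to convergent sequences in $\PGL(n,\R)$, and these do not affect (2). Thus $\MCG(S)$ acts by homeomorphisms. Each $V_\D$ is clearly open and $G_\D$-invariant.

\section{Describing a neck}\label{sec:neck}

\subsection{Jacobi matrices}
Let $\J\cong\R^{n-1}\times\R_+^{n-1}$ be the set of real symmetric tridiagonal matrices $J$ with diagonal $p\in\af$ and off-diagonal entries $a_1,\dots,a_{n-1}>0$. Such a matrix has simple spectrum $\ell\in\af^+$. Its \emph{weights} are $w_i=e_n^T\pi_ie_n$, where $\pi_i$ is the spectral projection for $\ell_i$. We use two classical facts \cite{Mos}. First, $J\mapsto(\ell,[w])$ is a diffeomorphism onto $\operatorname{int}\af^+\times(\R_+^n/\R_+)$. Second, the \emph{Toda flow} $\varphi_t$, given by
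\[\dot a_i=-\tfrac12a_i\langle\alpha_i,p\rangle,\qquad\dot p=\sum a_i^2\alpha_i,\]
fixes $\ell$ and multiplies $w_i$ by $e^{-t\ell_i}$, up to a common factor.

Define $q\in\af$, $\epsilon>0$ and a complex matrix $M$, all functions of $J$, by
\[\langle\alpha_i,q\rangle=2+\log\frac{i(n-i)|J|^2}{a_i^2},\qquad\epsilon=\frac{|J|}{|q|},\qquad M=J+\I\epsilon q.\]
Then $\langle\alpha_i,q\rangle>2$, and hence $|q|\geq2|\h|$. Also $\tr M=0$ and $\tr M^2=2\I\epsilon\langle p,q\rangle$. Along the Toda flow we have $\dot q=p$, so
\begin{equation}\label{eq:virial}
\frac{d}{dt}\langle p,q\rangle=|p|^2+\sum a_i^2\langle\alpha_i,q\rangle\geq|J|^2=|\ell|^2.
\end{equation}
Therefore each orbit meets $\J_0=\{\langle p,q\rangle=0\}$ exactly once, and does so transversely. In particular, $\J_0$ is a connected manifold of dimension $2n-3$.

\begin{lem}\label{lem:normal}
If $|q(J_j)|\to\infty$ and $\spec M(J_j)$ is bounded, then $J_j$ is bounded and every limit of $M(J_j)$ is a normal matrix.
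\end{lem}

\begin{proof}
Along a subsequence, $M(J_j)/|J_j|\to J_\infty+\I B$ with $|J_\infty|=|B|=1$. If $\langle\alpha_i,B\rangle\neq0$, then $a_i/|J_j|\to0$. So $J_\infty$ and $B$ commute. The limit is thus normal and non-zero, and has a non-zero eigenvalue. This bounds $|J_j|$.
\end{proof}

\begin{prop}\label{prop:Theta}
The map $\Theta=(\epsilon,\spec M):\J_0\to\R_+\times\Rc$ is a diffeomorphism.
\end{prop}

\begin{proof}
Consider a vector in the kernel of $d\Theta$, and denote derivatives along it by primes. The matrix $M$ has the cyclic vector $e_n$, and its characteristic polynomial is stationary. Hence $M'=[K,M]$ for some complex matrix $K$. Since $M$ and $M'$ are symmetric, we may take $K=K_+-K_+^T$ with $K_+$ strictly upper triangular. Put $k_i=K_{i,i+1}$. The imaginary part of the diagonal of $M'=[K,M]$ reads
\[\epsilon q'=2\sum a_i(\im k_i)\alpha_i.\]
Above the diagonal, $[K,M]$ agrees with $[K_+,M]$. So $\tr(M'K_+^*)=\tr([K_+,M]K_+^*)$. As $\tr([K_+,J]K_+^*)$ is real, taking imaginary parts gives
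\[\sum a_i'\im k_i=\epsilon\sum_{i<j}(q_i-q_j)|K_{ij}|^2.\]
Let $\eta=(\log|J|)'$. Since $\epsilon'=0$, we have $\eta=(\log|q|)'$, so $|\eta|\le|q'|/|q|$. The definition of $q$ gives $\langle\alpha_i,2\eta\h-q'\rangle=2a_i'/a_i$. Combining these identities,
\[4\sum_{i<j}(q_i-q_j)|K_{ij}|^2=\langle q',2\eta\h-q'\rangle\le|q'|^2\Big(\frac{2|\h|}{|q|}-1\Big)\le0.\]
Thus $K=0$ and $J'=0$. The dimensions agree, so $\Theta$ is a local diffeomorphism.

Suppose that $\Theta(J_j)$ converges in $\R_+\times\Rc$. Then $|J_j|$ and $|q(J_j)|$ are comparable, so both are bounded by Lemma \ref{lem:normal}. Both are bounded below because $|q|\geq2|\h|$. Hence the $a_i$ are bounded below, and $J_j$ stays in a compact set. So $\Theta$ is proper. It is therefore a covering of a simply connected space by a connected one.
\end{proof}

\subsection{The neck coordinates}
Let $N=\C\times\Rc\cong\C^{n-1}$, with points $y=(\tau,z)$. Define $\psi:\J\to N$ by
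\[\psi(\varphi_\theta J_0)=\big(\epsilon(J_0)e^{2\pi\I\theta},\ \spec M(J_0)\big),\qquad J_0\in\J_0,\ \theta\in\R.\]
By Proposition \ref{prop:Theta}, $\psi$ identifies $\J/\langle\varphi_1\rangle$ with $\{\tau\neq0\}$. Define $\ell:N\to\af^+$ by $\ell(\psi(J))=\spec J$ and $\ell(0,z)=\re z$. A \emph{dilation} of $N$ multiplies $\tau$ and all the $z_i$ by the same positive number.

\begin{lem}\label{lem:ell}
The map $\ell$ is continuous and proper, and it commutes with dilations.
\end{lem}

\begin{proof}
Let $J_j\in\J_0$ satisfy $\Theta(J_j)\to(0,z)$. Along a subsequence where $|q|$ is bounded, $J_j$ and $M(J_j)$ tend to $0$, and $z=0$. Along one where $|q|\to\infty$, Lemma \ref{lem:normal} gives $\spec J_j\to\re z$. This proves continuity. Homogeneity holds because scaling $J$ does not change $q$ or $\J_0$. Since $\ell$ vanishes only at the origin, it is proper.
\end{proof}

\begin{remark}\label{rem:fuchsian}
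Call $J$ \emph{Fuchsian} if $p\in\R\h$ and $a_i$ is proportional to $\sqrt{i(n-i)}$. These are the images of the $2\times2$ Jacobi matrices under the irreducible representation of $\mathfrak{sl}_2$, and they form a union of Toda orbits. For such $J\in\J_0$, the matrix $M$ lies in the image of $\mathfrak{sl}_2(\C)$ and has $\tr M^2=0$, so it is nilpotent. As $\Theta$ is injective, the Fuchsian matrices are exactly those with $z=0$.
\end{remark}

\subsection{Coordinates on $Y^+_\D$}
Let $c\in\D$ be oriented, and let $\gamma,\Gamma_L,\Gamma_R$ be as in Section \ref{sec:top}. A point of $Y_\D^+$ gives representations $\rho_L$ of $\Gamma_L$ and $\rho_R$ of $\Gamma_R$, up to conjugation.

\begin{definition}
A \emph{bridge} across $c$ assigns to each point of $Y^+_\D$ a cyclic vector $v$ of $\log\rho_L(\gamma)$ and a cyclic covector $v^*$ of $\log\rho_R(\gamma)$. Both are taken up to scale, and must vary continuously and equivariantly under conjugation. We require that, whenever the two sides are glued to a positive representation $\rho$, the numbers $w_i=v^*(\pi_iv)$ have a common sign. Here the $\pi_i$ are the spectral projections of $A=\log\rho(\gamma)$.
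\end{definition}

To construct a bridge, extend $\D$ to a pants decomposition $\Pc$. In each of the two lifted pairs of pants along the axis of $\gamma$, choose a vertex not fixed by $\gamma$. Take $v$ in the line of the left flag, and $v^*$ vanishing on the hyperplane of the right flag. The $w_i$ never vanish, because $v$ and $v^*$ are cyclic. At a Fuchsian point they are proportional to $\binom{n-1}{i-1}r^{i}$, where $r>0$ because the axis separates the two vertices. Since spaces of positive representations are connected, this is a bridge. We call it \emph{standard}.

Given a bridge, there is a unique $J_c\in\J$ such that $(A,[v],[v^*])$ is conjugate to $(J_c,[e_n],[e_n^T])$. The \emph{twist flow} along $c$ conjugates the right side by $e^{tA}$. It does not depend on the orientation of $c$, and its time one map is a Dehn twist. It acts on $J_c$ by $\varphi_t$ and fixes the matrices of the other curves. We let it act trivially where $c$ is pinched. For standard bridges, a gluing of Fuchsian pieces is Fuchsian exactly when every $J_c$ is Fuchsian.

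\begin{prop}\label{prop:FN}
For $\D'\subset\D$, restriction and the maps $J_c$ identify $Y^+_{\D'}$ homeomorphically with $\{(x,(J_c))\in Y^+_\D\times\J^{\D\setminus\D'}:\spec J_c=\ell_c(x)\}$.
\end{prop}

\begin{proof}
The action in Theorem \ref{thm:FG}(3) multiplies the $w_i$ by arbitrary positive factors. So the map is a morphism of principal bundles over the same base.
\end{proof}

For a pair of pants $P$, complete the three maps $\ell_d$ to linear coordinates on $\X(P)$ by $(n-1)(n-2)$ \emph{internal parameters}, as in \cite{Zha}. Applying Proposition \ref{prop:FN} to $\D\subset\Pc$ gives
\begin{equation}\label{eq:FN}
Y_\D^+\cong\J^{\Pc\setminus\D}\times(\af^+)^\D\times(\af^+)^s\times\R^{(n-1)(n-2)(2g-2+s)}.
\end{equation}

\section{Coordinate description of the topology of $\Hc(S)^{\aug}$}\label{sec:coord}

Orient the curves of $\D$ and choose bridges across them. For $\mu\in V_\D$ and $c\in\D$, put $y_c(\mu)=(0,z_c)$ if $c$ is pinched, and $y_c(\mu)=\psi(J_c)$ otherwise. Then $\Psi_\D=(x,(y_c),(z_d))$ maps $V_\D$ to
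\[W_\D=\{(x,(y_c),(z_d))\in Y_\D^+\times N^\D\times\Rc^s:\ \ell(y_c)=\ell_c(x),\ \re z_d=\ell_d(x)\}.\]
By \eqref{eq:FN} and Lemma \ref{lem:ell}, $W_\D$ is the product in Theorem \ref{thm:A}. Its coordinates are the matrices $J_c$ for $c\in\Pc\setminus\D$, the $y_c$ for $c\in\D$, the residues at the punctures of $S$, and the internal parameters.

\begin{thm}\label{thm:main}
For any choice of bridges, $\Psi_\D$ induces a homeomorphism from $U_\D=V_\D/G_\D$ to $W_\D$.
\end{thm}

\subsection{$\Psi_\D$ is a homeomorphism}
By Propositions \ref{prop:Theta} and \ref{prop:FN}, $\Psi_\D$ maps the $\D'$-stratum onto the set where $\tau_c=0$ exactly for $c\in\D'$. Its fibers are the $G_\D$-orbits. So the induced map is a bijection. To compare topologies, we express the relative position of the two sides of $c$ in terms of $J_c$.

\begin{lem}\label{lem:frame}
In the setting of Section \ref{sec:top}, let $t_j\in\R$, $k_j=e^{t_jA_j}b_j$ and $J_j=\varphi_{t_j}J_c(\mu^j)$. Define $r_j\in\af$ by $\langle\alpha_i,r_j\rangle=-2\log a_i(J_j)$. Then there are bounded sequences $f_j,f_j'$ in $\PGL(n,\R)$ with
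\[A_j=f_je^{r_j/2}J_je^{-r_j/2}f_j^{-1},\qquad k_j=f_je^{r_j}f_j'.\]
\end{lem}

\begin{proof}
Let $v_j$ and $v_j^*$ be the bridge data of $\rho^j|_{\Gamma_L}$ and $b_j^{-1}\rho^jb_j|_{\Gamma_R}$. They converge up to scale. By the definition of $J_j$, some $T_j$ carries $(J_j,[e_n],[e_n^T])$ to $(A_j,[v_j],[v_j^*k_j^{-1}])$. Put $f_j=T_je^{-r_j/2}$ and $f_j'=e^{-r_j/2}T_j^{-1}k_j$. Then both formulas hold.

The matrix $C_j=e^{r_j/2}J_je^{-r_j/2}$ has entries $1$ above the diagonal and $a_i^2$ below it. It is bounded, because $|J_j|=|\ell_c(\mu^j)|$. So the basis $(C_j^ie_n)_{0\le i<n}$ is bounded and has determinant $\pm1$. Up to scale, $f_j$ carries it to the basis $(A_j^iv_j)$, which converges to a basis. Hence $f_j$ is bounded. The same argument with covectors bounds $f_j'$, which carries $(b_j^{-1}A_jb_j,[v_j^*])$ to $(C_j^T,[e_n^T])$.
\end{proof}

\begin{prop}\label{prop:conv}
Let $\mu$ lie in the $\D$-stratum and let $\mu^j\in V_\D$. Then $\mu^j\to\mu$ if and only if $\Psi_\D(\mu^j)\to\Psi_\D(\mu)$.
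\end{prop}

\begin{proof}
Assume (1) of Definition \ref{def:top}. Fix $c\in\D$ and put $z=z_c(\mu)$. We must show that (2) holds at $c$ if and only if $y_c(\mu^j)\to(0,z)$. If $z=0$, then (2) is vacuous, and $y_c(\mu^j)\to0$ by Lemma \ref{lem:ell}. Along pinched indices there is nothing to prove. So let $z\neq0$, and suppose that $c$ is never pinched.

Take any $t_j$, and use the notation of Lemma \ref{lem:frame}. Put $q_j=q(J_j)$. Since $|J_j|\to|\re z|>0$, the difference $q_j-r_j$ is bounded. So $k_jo$ is a bounded distance from $f_je^{q_j}o$, and its distance from $o$ is $|q_j|+O(1)$. Suppose $|q_j|\to\infty$, and pass to a subsequence on which $f_j\to f$ and $q_j/|q_j|\to B$. Then $k_jo\to f\xi_B$. The limit $f^{-1}Af$ of $C_j$ preserves the flag of $\xi_B$. Moreover, $C_j+\I|J_j|q_j/|q_j|$ is conjugate to $M(J_j)$. By \eqref{eq:xi}, we conclude that
\begin{equation}\label{eq:crit}
k_jo\to\xi(A,z)\iff|q_j|\to\infty\ \text{ and }\ \spec M(J_j)\to z.
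\end{equation}
Reversing $c$ replaces $k_j,C_j,q_j,z$ by $k_j^{-1},-C_j^T,-q_j,-z$ in this argument, and leads to the same criterion.

If $y_c(\mu^j)\to(0,z)$, choose $t_j$ so that $J_j\in\J_0$. Then the right side of \eqref{eq:crit} holds, which gives (2). Conversely, suppose that both sides of \eqref{eq:crit} hold for some $t_j$. Since $\tr M(J_j)^2\to0$, we get $\langle p(J_j),q_j\rangle=o(|q_j|)$. By \eqref{eq:virial}, a change of $t_j$ by $o(|q_j|)$ brings $J_j$ to $\J_0$. As $b_j^{-1}A_jb_j$ is bounded, this moves $k_jo$ by $o(|q_j|)$, and so does not change its limit. Applying \eqref{eq:crit} to the new $t_j$ gives $y_c(\mu^j)\to(0,z)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\mu$ lie in the $\D'$-stratum, where $\D'\subset\D$. Our bridges restrict to bridges for $\D'$. On $V_{\D'}$, the map $\Psi_\D$ is $\Psi_{\D'}$ followed by a map $W_{\D'}\to W_\D$. By Propositions \ref{prop:Theta} and \ref{prop:FN}, the latter is a covering of an open set. So Proposition \ref{prop:conv} for $\D'$ shows that $\Psi_\D$ is sequentially continuous at $\mu$. It also shows that every sequence converging to $\Psi_\D(\mu)$ lifts to one converging to $\mu$. Hence $\Psi_\D$ is continuous and open.
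\end{proof}

It follows that the preimages of neighborhoods in $U_\D$ form a neighborhood basis at each point of the $\D$-stratum. In particular, $\Hc(S)^{\aug}$ is first countable.

\begin{prop}\label{prop:three}
For $n=3$, $\Hc(S)^{\aug}$ is homeomorphic to the augmented deformation space of \cite{Lof,LZ}, by a map preserving strata and holonomy.
\end{prop}

\begin{proof}
A residue is now the set of cube roots of a complex number. So $z\mapsto\re z$ is one-to-one over the walls of $\af^+$ and two-to-one over the interior. By \cite[\S\S3, 4]{LZ}, a point of their space is likewise given by its holonomy, together with a choice of bulge $\pm\infty$ wherever the boundary holonomy has distinct eigenvalues. Convergence there means convergence of the holonomy and, at those ends, of the bulge. The bulge of an unpinched curve is the component of the twist transverse to $\ell_c$.

If $\ell_c(\mu)$ is on a wall, it has one preimage in $N$, so $y_c$ converges automatically by Lemma \ref{lem:ell}. Otherwise $b_jo$ stays near the flat of $A_j$, at a position given by the twist up to a bounded error. The two points $\xi(A,z)$ are the two directions in this flat orthogonal to $\ell_c$. So (2) of Definition \ref{def:top} says that the bulge tends to the corresponding $\pm\infty$.
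\end{proof}

\subsection{The action of the mapping class group}

\begin{lem}\label{lem:short}
Let $\mu$ lie in the $\D$-stratum and let $\Lambda>0$. There is a finite set $\Gamma$ of curves not crossing $\D$ such that, on a neighborhood of $\mu$, every curve of length at most $\Lambda$ is in $\Gamma$.
\end{lem}

\begin{proof}
Let $\mu^j\to\mu$ and $L_{\mu^j}(\delta_j)\le\Lambda$. Let $\nu$ consist of a filling system in each component of $S\setminus\D$. Its length is bounded along $\mu^j$. Suppose first that the $\delta_j$ are non-peripheral in one component $\Sigma$. By Theorem \ref{thm:length}(3), there are $X_j\in\T(\Sigma)$ on which $\delta_j$ and $\nu\cap\Sigma$ have bounded length. The $X_j$ lie in a compact set, so the $\delta_j$ take finitely many values.

It remains to rule out that all the $\delta_j$ cross some $c\in\D$. In that case $\delta_j$ contains an arc crossing the annulus of $S\setminus\nu$ around $c$. Let $t_j\in\mathbb Z$ be the number of times it winds, up to a bounded error. For fixed $\eta\in\Gamma_L$ and $\eta'\in\Gamma_R$, the loop $\eta\gamma^{t_j}\eta'\gamma^{-t_j}$ is made of two copies of this arc and boundedly many arcs of $\nu$. By Theorem \ref{thm:length}(1) its length is bounded, and so is its trace
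\[\tr\big(\rho^j(\eta)\,k_j\,(b_j^{-1}\rho^j(\eta')b_j)\,k_j^{-1}\big).\]
By Burnside's theorem, the limiting images of $\Gamma_L$ and $\Gamma_R$ each span all matrices. So $k_j$ is bounded. By Lemma \ref{lem:frame}, $J_j$ stays in a compact subset of $\J$. This contradicts $\tau_c(\mu^j)\to0$.
\end{proof}

\begin{lem}\label{lem:proper}
Let $\mu$ lie in the $\D$-stratum. If $\mu^j\to\mu$ and $g_j\mu^j\to\mu'$ with $g_j\in\MCG(S)$, then a subsequence of the $g_j$ lies in one coset $g_0G_\D$, and $g_0\mu=\mu'$.
\end{lem}

\begin{proof}
Take $\nu$ as above. By Lemma \ref{lem:short} at $\mu'$, the systems $g_j\nu$ take finitely many values. The group $G_\D$ has finite index in the stabilizer of $\nu$, which gives the coset. Along it, $g_j\mu^j\to g_0\mu$ by Proposition \ref{prop:conv}. Finally, limits are unique. Indeed, the curves of bounded length determine the stratum of a limit by Lemma \ref{lem:short}, and the coordinates then determine the point.
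\end{proof}

Thus $\Q=\Hc(S)^{\aug}/\MCG(S)$ is Hausdorff. Near $[\mu]$ it is the quotient of $U_\D$ by the finite group $\Stab(\mu)/G_\D$. The next proposition completes the proof of Theorem \ref{thm:A}.

\begin{prop}\label{prop:linear}
Let a finite subgroup $H\subset\Stab(\D)/G_\D$ fix $x_0\in Y^+_\D$. There are bridges, a linear representation $E$ of $H$, and a smooth equivariant map $e$ from a neighborhood of $x_0$ in $Y_\D$ to $E$, with the following properties.
\begin{enumerate}
\item The map $((y_c),(z_d),e)$ embeds the part of $U_\D$ over this neighborhood as an open subset of $N^\D\times\Rc^s\times E$.
\item $H$ acts linearly on $N^\D\times\Rc^s$, by compositions of permutations of factors, rotations of the $\tau_c$, and maps $z_c\mapsto-z_c$.
\item If $x_0$ is Fuchsian, then $\T(S)^{\aug}$ corresponds to $(\C\times0)^\D\times0\times E_0$ for a subspace $E_0\subset E$.
\end{enumerate}
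\end{prop}

\begin{proof}
The map $((\ell_c),(\ell_d))$ is an equivariant submersion on $Y_\D$. It restricts to a submersion from the Fuchsian submanifold to a product of lines $\R\h$. By averaging, we can complete it by an equivariant map $e$ to local coordinates at $x_0$. If $x_0$ is Fuchsian, we can do this so that the Fuchsian submanifold is the product of those lines with a subspace $E_0$. Now (1) holds for any bridges, by Theorem \ref{thm:main}. Also (3) holds for standard bridges, by Remark \ref{rem:fuchsian}. We modify the standard bridges to obtain (2).

Where $c$ is not pinched, write $\ell=\ell_c$ and $\Delta_i=\prod_{k\ne i}(\ell_i-\ell_k)$, and put $u_c=(\log|w_i\Delta_i|)_i$. We view $u_c$ in $\af$ by working modulo constants. Call a map $Y^+_\D\to\af$ \emph{admissible} at $c$ if it has the form $(f(\ell_i))_i$, where $f$ is a polynomial of degree less than $n$ with coefficients continuous on $Y_\D^+$. Adding such a map to $u_c$ amounts to replacing $v$ by $e^{f(A)}v$, which is again a bridge. Conversely, two cyclic vectors or covectors differ by an invertible polynomial $f(A)$. Hermite interpolation of $\log|f|$ on the spectrum shows that a change of bridge changes $u_c$ by an admissible map.

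Let $(\hat v,\hat v^*)$ be a bridge for the opposite orientation, and put $\hat w_i=\hat v^*(\pi_i\hat v)$. Since $\pi_i=\adj(\ell_i-A)/\Delta_i$ has rank one,
\[w_i\hat w_i\Delta_i^2=\hat v^*\big(\adj(\ell_i-A)v\big)\cdot v^*\big(\adj(\ell_i-A)\hat v\big).\]
Each factor on the right involves one side of $c$ only. It is a polynomial in $\ell_i$ that, by cyclicity, has no zero on the spectrum at any point of $Y^+_\D$. So reversing $c$ replaces $(\ell,u_c)$ by $(\iota\ell,\iota u_c)$, up to an admissible map. Apply the same identity to a Jacobi matrix, with $\hat v=e_1$ and $\hat v^*=e_1^T$. Both factors equal $a_1\cdots a_{n-1}$. Hence $(\ell,u)\mapsto(\iota\ell,\iota u)$ is the involution $(p,a_i)\mapsto(\iota p,a_{n-i})$ of $\J$. This acts on $N$ by $(\tau,z)\mapsto(\tau,-z)$.

Therefore the preimage of $H$ in $\MCG(S)$ acts on $(u_c)$ by permutations and $\iota$, plus a cocycle. The cocycle takes values in the space $\mathcal A$ of admissible tuples whose $c$-th entry lies in $\R\h$ at Fuchsian points, because mapping classes preserve Fuchsian representations. On $G_\D$ it takes values in $\mathcal A_0=\bigoplus_c\R\ell_c$. So it defines a class in $H^1(H,\mathcal A/\mathcal A_0)$, which vanishes since $H$ is finite. After changing the bridges by an element of $\mathcal A$, the cocycle takes values in $\mathcal A_0$. This change preserves (3). Elements of $\mathcal A_0$ act by rotating the $\tau_c$, so (2) holds on the open stratum, and everywhere by continuity.
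\end{proof}

\section{Positive representations via regular differentials}\label{sec:diff}

A \emph{regular $k$-differential} on a noded Riemann surface is holomorphic away from the nodes and punctures, and has poles of order at most $k$ there. Its \emph{residues}, the coefficients of $(dw/w)^k$, must differ by the factor $(-1)^k$ on the two sides of a node. These differentials form a vector bundle over each chart of $\Mb$. A convergent sequence in this bundle converges locally uniformly in the uniformizing coordinates of each limit component; see \cite{HK,Lof}.

In this section, an \emph{isomorphism} is a homeomorphism that lifts locally to equivariant homeomorphisms of orbifold charts, and that preserves the topological type of the multi-curve attached to each point. We show that every compact subset of $\Q$ can be pushed close to $\Mb$, and that $\Mb$ has a neighborhood isomorphic to $\K$.

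\subsection{Compressing towards the Fuchsian locus}

\begin{prop}\label{prop:compress}
Let $K\subset\Q$ be compact and let $O$ be a neighborhood of $\Mb$. Some automorphism of $\Q$ is the identity near $\Mb$ and maps $K$ into $O$.
\end{prop}

\begin{proof}
For a pants decomposition $\Pc$, let $\nu_\Pc$ consist of the three figure-eight curves in each pair of pants. Put $F(\mu)=\min_\Pc L_\mu(\nu_\Pc)$. This is finite, and it is continuous on $\Q$ by Lemma \ref{lem:short}. By Theorem \ref{thm:length}(2) and Lemma \ref{lem:ell}, a bound on $L_\mu(\nu_\Pc)$ confines $\mu$ to a compact subset of $U_\Pc$. So $F$ is proper, and we may assume that $K$ is a sublevel set of $F$.

Write $[\mu']\preceq_\Lambda[\mu]$ if, for some representatives, $L_{\mu'}(\delta)\le L_\mu(\delta)$ for every curve $\delta$ with $L_\mu(\delta)\le\Lambda$. This relation is transitive.

\emph{Step 1: there are $\Lambda\geq\max_KF$ and an open set $O'\supset\Mb$ such that $[\mu']\preceq_\Lambda[\mu]$ and $[\mu]\in O'$ imply $[\mu']\in O$.}
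Suppose not. By compactness of $\Mb$, there are $\mu^j\to X\in\T(S)^{\aug}$ and points $\hat\mu^j$ outside the preimage of $O$ with $L_{\hat\mu^j}(\delta)\le L_{\mu^j}(\delta)$ whenever $L_{\mu^j}(\delta)\le j$. Let $\D$ be the multi-curve of $X$. Filling systems of the components of $S\setminus\D$ have bounded length for $\hat\mu^j$ when $j$ is large. So $\hat\mu^j\in V_\D$, and Theorem \ref{thm:length}(2) and (4) give $x(\hat\mu^j)\to x(X)$. All residues of $X$ vanish, so $\hat\mu^j\to X$. This is a contradiction.

\emph{Step 2: each $[\mu]\in K\setminus\Mb$ is moved by an automorphism $\Phi$, compactly supported in $\Q\setminus\Mb$, such that $\Phi(a)\preceq_\Lambda a$ for all $a$, and $F(\Phi(a))<F(a)$ for each $a\in K$ that $\Phi$ moves.}
Let $\D$ be the multi-curve of $\mu$, and put $H=\Stab(\mu)/G_\D$. Take an $H$-invariant set $\Gamma$ as in Lemma \ref{lem:short}. Call a component $\Sigma$ \emph{active} if its representation is not in $\T(\Sigma)$. At least one component is active.

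By Theorems \ref{thm:length}(3) and \ref{thm:FG}(1), there is a smooth vector field on $Y_\D$ near $x(\mu)$ with the following properties. It vanishes on the inactive factors. The non-peripheral curves of $\Gamma$ in active components have lengths with negative derivative. For each puncture $d$ of $S\setminus\D$, the derivative of $\ell_d$ is identically $-\ell_d$ if $\ell_d(\mu)\ne0$, and identically $0$ otherwise. Averaging makes the field $H$-invariant. Its flow preserves $Y^+_\D$. In the chart of Proposition \ref{prop:linear}, the flow lifts to an equivariant local flow $\phi_t$ on $U_\D$, by dilating the $y_c$ and $z_d$.

Choose a small, continuous, $H$-invariant function $\chi\geq0$ that is supported near $\mu$, is positive at $\mu$, and is $\frac12$-Lipschitz along flow lines. A small multiple of the short-time average of a bump function will do. Then $\Phi(a)=\phi_{\chi(a)}(a)$ is an automorphism, and it increases the length of no curve in $\Gamma$. If $a\in K$ is near $\mu$, a system $\nu_\Pc$ realizing $F(a)$ lies in $\Gamma$. Then $\Pc\supset\D$, so $\nu_\Pc$ contains a non-peripheral curve of an active component. This gives the strict inequality.

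\emph{Step 3.} Choose finitely many of these automorphisms so that each point of $K\setminus O'$ is moved by one of them. Their composition $\Phi$ maps $K$ into itself. By compactness, it decreases $F$ by a definite amount on $K\setminus O'$. So every orbit starting in $K$ meets $O'$ within a bounded time. By Step 1 it stays in $O$ from then on. A high power of $\Phi$ is the required map.
\end{proof}

\subsection{Twist flows on regular differentials}
Let $\K^0\subset\K$ be the subbundle with zero residues at the punctures of $S$. These residues can be prescribed freely, by Riemann-Roch, so $\K\cong\K^0\oplus\Rc^s$. Here mapping classes permute the factors of $\Rc^s$. Let $\Hc^0\subset\Hc(S)$ be the smooth manifold on which all $\ell_d$ vanish.

Let $V_k$ be the dual of the space of tensors $P(w)\partial_w^{k-1}$ on the upper half plane, where $P$ is a real polynomial of degree at most $2k-2$. Fix an isomorphism $\mathfrak{sl}_n(\R)\cong\bigoplus_{k=2}^nV_k$ of $\mathfrak{sl}_2$-modules. The tangent space to $\Hc^0$ at $X\in\T(S)$ is the parabolic cohomology $\bigoplus_{k\geq2}H^1_{\rm par}(S,V_k)$, and the summand $k=2$ is tangent to $\T(S)$. A $k$-differential $\sigma=f(w)dw^k$ defines the closed $V_k$-valued form $\omega_\sigma(P)=\re(Pf\,dw)$. The Eichler-Shimura theorem \cite[Theorem 8.4]{Shi} says that $\sigma\mapsto[\omega_\sigma]$ is an isomorphism from the differentials with zero residues to $H^1_{\rm par}(S,V_k)$. Thus, over $\T(S)$, the bundle $\K^0$ is the normal bundle of $\T(S)$ in $\Hc^0$. The derivatives of the twist flows act on it.

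\begin{prop}\label{prop:twist}
Let $\Pc$ be a pants decomposition, and let $\T_\Pc\cong\C^\Pc$ be the image of $\T(S)^{\aug}\cap V_\Pc$ in $U_\Pc$. Over $\T_\Pc$, the real vector bundle $\K^0$ is the pullback of a bundle on the space $[0,\infty)^\Pc$ of lengths, in such a way that the twist flows along $\Pc$ act trivially on the fibers of the latter.
\end{prop}

\begin{proof}
Fix $k$. For each pair of pants $P$, normalize its Fuchsian holonomy as a continuous function of the boundary lengths in $[0,\infty)^3$. Choose a continuous complement $C_P$ to the coboundaries in the space of $V_k$-valued cocycles. For each lift of $P$, the form $\omega_\sigma$ has a unique primitive whose period cocycle $\kappa_P$ lies in $C_P$. The cocycle $\kappa_P$ is continuous on $\K^0$. Over $\T(S)$ it is invariant under the twist flows.

Let $c\in\Pc$ have hyperbolic length $l$. Let $A$ be the vector field on the half plane whose time one flow is the holonomy of $\gamma$. Then $\beta=A^{k-1}$ is a functional on $V_k$ invariant under $e^{tA}$. In a coordinate $\zeta$ on the left of $c$ with $A=\partial_\zeta$, write $\sigma=a(\zeta)d\zeta^k$. Let $a_0$ be the constant Fourier coefficient of $a$. It is continuous on $\K^0$, and at a node it is $(2\pi\I)^k$ times the residue. We have $\beta(\omega_\sigma)=\re(a\,d\zeta)$, so $\beta(\kappa_P(\gamma))=\re a_0$ for the pair of pants $P$ on the left.

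Suppose $l>0$. The primitives $\Phi_L$ and $\Phi_R$ for the two sides of $c$ differ by a constant vector. Let $\theta$ be the Fenchel-Nielsen twist divided by $l$, and put
\[\beta_c=l\,\big(\beta(\Phi_L-\Phi_R)-\theta\re a_0\big).\]
In a deformation with tangent $[\omega_\sigma]$, the vector $m=\Phi_L-\Phi_R$ is the derivative of the element that glues the two sides. Twisting multiplies that element on the left by $e^{tA}$. So it replaces $m$ by $e^{tA}m+\int_0^te^{t'A}\dot A\,dt'$, where $\dot A$ is the derivative of $\log\rho(\gamma)$. For $t=1$ the integral is $\kappa_P(\gamma)$. Hence $\beta(m)$ increases by $t\re a_0$. Since $\theta$ increases by $t$, the function $\beta_c$ is twist invariant. The same formula shows that the twist flows preserve the splitting by $k$.

We claim that $\beta_c$ extends continuously to $l=0$ with value $\pi\im a_0$. Let $w_L$ and $w_R$ be the points where the seams defining $\theta$ meet the boundary of the standard collar of $c$. Then $\zeta(w_R)-\zeta(w_L)=\theta-\I(\pi/l+O(1))$, and
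\[\beta(m)=\beta(\Phi_L(w_L))-\beta(\Phi_R(w_R))+\re\int_{w_L}^{w_R}a\,d\zeta.\]
Along a convergent sequence in $\K^0$, the first two terms are bounded, as one sees in the normalization of the respective pair of pants. Also, $a$ is bounded on both boundary circles of the collar. So the Fourier series of $a-a_0$ has a bounded primitive on the collar. Thus $\beta_c=\pi\im a_0+O(l)$, as claimed.

The bundle map $((\kappa_P),(\beta_c))$ is therefore continuous. It is injective on every fiber. Indeed, if it kills $\sigma$, then $a_0=0$ at each node. At every other curve, $m$ is invariant under $\gamma$ and killed by $\beta$, so $m=0$. Hence $\sigma$ has zero residues and zero periods on each component, and it vanishes by Eichler-Shimura.

The target $\bigoplus C_P\oplus\R^\Pc$ is pulled back from $[0,\infty)^\Pc$. The image subbundle is constant along twist orbits over $\T(S)$, and hence everywhere by continuity. So it descends to $[0,\infty)^\Pc$.
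\end{proof}

\subsection{A neighborhood of the Fuchsian locus}
Our coordinate changes need not be differentiable, so the tubular neighborhood theorem does not apply to $\Q$. We first deform $\Q$ to a smooth orbifold, using the following result.

\begin{thm}[Siebenmann]\label{thm:Sie}
Let $\Z\to[0,1]$ be a family of orbifolds with metrizable, partitioned total space. Suppose that it is locally of the form $[0,1]\times W/H$, where $H$ is a finite group acting linearly on a vector space $W$, and the partition comes from an $H$-invariant finite arrangement of subspaces of $W$. Then each compact subset of a fiber $\Z_t$ has a neighborhood $O\subset\Z_t$ whose inclusion extends to a partition-preserving open orbifold embedding $I\times O\to\Z$ over a neighborhood $I$ of $t$.
\end{thm}

For the underlying spaces, which are locally cone-like once the partition is refined by orbit type, this is the stratum-preserving union lemma for submersions \cite[Theorem 5.4 and \S6]{Sie}. The embedding lifts to charts by Palais' covering homotopy theorem \cite[II.7.3]{Bre}. Consequently, if $\F\subset\Z$ is a compact union of pieces of the partition, then $\F_0\subset\Z_0$ and $\F_1\subset\Z_1$ have isomorphic neighborhoods.

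\begin{prop}\label{prop:tube}
There is an isomorphism from $\K$ onto an open subset of $\Q$ that maps the zero section onto $\Mb$.
\end{prop}

\begin{proof}
By Theorem \ref{thm:length}(3) and the hyperbolic collar lemma, there is $\varepsilon>0$ such that simple curves with $|\ell_c|\le\varepsilon$ never cross. For $t\in[0,1]$, modify the definition of $\Hc(S)^{\aug}$ by requiring $\ell_d=(1-t)\re z_d$ at the punctures $d$ of $S$. The charts and lemmas of Section \ref{sec:coord} are unchanged, with $t$ as an extra coordinate. Keep the pairs $(t,\mu)$ such that $|\ell_c|\geq t\varepsilon$ for every non-peripheral simple curve $c$ of $S$ with finite length. Divide by $\MCG(S)$ and by the twist flows along the curves with $|\ell_c|=t\varepsilon$. Call the result $\Z$.

To a point of $\Z$ we attach the multi-curve of all $c$ that are pinched or have $|\ell_c|=t\varepsilon$. Let $\F\subset\Z$ be the compact set of points coming from $\T(S)^{\aug}$. We partition $\Z$ by the type of the multi-curve and by membership in $\F$. Note that $(\Z_0,\F_0)=(\Q,\Mb)$.

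\emph{Step 1: Theorem \ref{thm:Sie} applies near $\F$.}
A point of $\F$ with multi-curve $\D$ is an orbit of the compact torus of twists in $U_\D$. By Lemma \ref{lem:short}, only the constraints for $c\in\D$ matter near this orbit. By Lemma \ref{lem:proper}, $\Z$ is Hausdorff, and only the finite stabilizer $H$ of the orbit identifies nearby points of $U_\D$. Use the chart of Proposition \ref{prop:linear}.

By Lemma \ref{lem:ell}, there is a homeomorphism of $N=\C\times\C^{n-2}$ that preserves each dilation orbit and turns $|\ell|$ into the Euclidean norm. In the new coordinates $(\tau,R)$, the constraint reads $|\tau|\geq r$, where $r=\sqrt{\max(0,t^2\varepsilon^2-|R|^2)}$. The circles $|\tau|=r$ are collapsed. Replacing $|\tau|$ by $|\tau|-r$ identifies the quotient with $[0,1]\times N$. Both changes commute with rotations and with $z\mapsto-z$, and they preserve $\{z=0\}$. The new $\tau_c$ vanishes exactly when $c$ belongs to the attached multi-curve. This gives the required local form.

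\emph{Step 2: the fiber $\Z_1$.}
No curve is pinched near $\F_1$. There, $\Z_1$ is obtained from the smooth orbifold $(\Hc^0\times\Rc^s)/\MCG(S)$ by cutting along the hypersurfaces $|\ell_c|=\varepsilon$ and collapsing the twist circles, as in \cite{Ler}. It is again a smooth orbifold. Its charts consist of the functions $\sqrt{|\ell_c|-\varepsilon}\,e^{2\pi\I\theta_c}$, for smooth twist angles $\theta_c$, together with twist-invariant coordinates. The suborbifold $\F_1$ is transverse to all intersections of the collapsed hypersurfaces, so it has a tubular neighborhood compatible with them. Its normal bundle is obtained from $\K^0\oplus\Rc^s$ over $\{X\in\T(S):\text{all }|\ell_c|\geq\varepsilon\}$ by dividing by $\MCG(S)$, and by the derivatives of the twist flows on the boundary faces.

\emph{Step 3: the normal bundle.}
Form a second family $\Z'$ by the same cutting and collapsing applied to $[0,1]\times\K$. By Proposition \ref{prop:twist}, $\Z'$ is an orbifold vector bundle over $\F$. Equivariant vector bundles are locally trivial, so by Step 1 Theorem \ref{thm:Sie} applies to $\Z'$ and its zero section. We have $\Z'_0=\K$, and $\Z_1'$ is the normal bundle in Step 2.

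Thus the Fuchsian loci and zero sections have isomorphic neighborhoods in $\Q=\Z_0$, in $\Z_1$, in $\Z_1'$, and in $\Z_0'=\K$. A small open disc bundle in $\K$ is isomorphic to $\K$, which finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
We use Brown's monotone union argument \cite{Bro}. Let $D_r\subset\K$ be the closed disc bundle of radius $r$, and let $K_j$ be a compact exhaustion of $\Q$. Let $e_1:\K\to\Q$ be the embedding in Proposition \ref{prop:tube}, and suppose that an embedding $e_j$ with the same properties has been constructed.

By Proposition \ref{prop:compress}, some automorphism $\Phi$ maps $K_j\cup e_j(D_{j+1})$ into $e_j(D_{j+1})$, and is the identity on $e_j(D_r)$ for some $r>0$. Let $R$ be a radial automorphism, supported in $e_j(D_{j+1})$, that maps $e_j(D_j)$ into $e_j(D_r)$. Put $e_{j+1}=R^{-1}\Phi^{-1}Re_j$. Then $e_{j+1}=e_j$ on $D_j$, and $e_{j+1}(D_{j+1})\supset K_j$. The maps $e_j$ therefore stabilize on compact sets, and their limit is a surjective open embedding with the required properties.
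\end{proof}

\appendix
\section{The proof of Theorem \ref{thm:length}}

\begin{proof}[Proof of (1)]
For closed $\Sigma$, Martone-Zhang \cite[Theorem 1.1]{MZ} show that $L_\rho$ is the intersection number with a geodesic current. A geodesic crossing the axis of $\delta$ meets one of the lifted arcs transversely. The geodesics transverse to a closed arc of $\delta_i$ that is at most one period long have measure at most $2L_\rho(\delta_i)$. This proves the inequality. If $\Sigma$ has punctures, the representations whose peripheral elements have distinct eigenvalues are dense. They extend to a closed surface by Theorem \ref{thm:FG}, so the inequality follows by continuity.
\end{proof}

Put $L^k_\rho(\delta)=(\lambda_1+\dots+\lambda_k)(\rho(\delta))$, so that $L=\sum_{k<n}L^k$. The next lemma is a variant of the convexity theorems of \cite{BBFS,Gup}.

\begin{lem}\label{lem:convex}
There are real-analytic coordinates identifying $\X(\Sigma)$ with an open convex set on which every $L^k(\delta)$ is convex. If $\Sigma$ has punctures, those of Theorem \ref{thm:FG}(1) have this property.
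\end{lem}

\begin{proof}
Call an $\mathrm{SL}(n,\R)$-valued function \emph{good} if each of its minors is either zero or positive and log-convex. Products of good functions are good, by the Cauchy-Binet formula, and so are pointwise limits. The spectral radius of each exterior power of a good function is log-convex \cite{Kin}. So it suffices to show that $\rho(\delta)$ is conjugate to a good function.

Suppose that $\Sigma$ has punctures. By \cite[\S9]{FG}, each co-oriented lifted edge has a projective basis adapted to the flags at its ends. The change of basis across a triangle is a triangular matrix whose minors are non-negative combinations of exponentials of linear functions. Its diagonal part is \emph{monomial}, that is, the exponential of a linear function. Reversing the co-orientation changes the basis by a monomial diagonal matrix and a fixed antidiagonal matrix of signs. The holonomy of $\delta$ is the product of the matrices of the triangles that it crosses, so it is good.

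Suppose that $\Sigma$ is closed. Cut it along a non-separating simple curve $c$, and spin a triangulation of the complement around $c$. At each crossing of a lift of $c$, a lift of $\delta$ passes through two infinite periodic fans of edges. Let $T$ be the triangular matrix for one period of the first fan, and let $D$ be its diagonal part. The flag at the common vertex is repelling for $T$. So $T^mD^{-m}$ converges to the unipotent matrix $u$ with $T=uDu^{-1}$. Thus $u$ is good, and it carries the basis of the first edge to an eigenbasis. In the same way, a good matrix $u'=\lim D'^{-m}T'^m$ carries an eigenbasis to the basis of the last edge of the second fan.

The two eigenbases differ by a diagonal matrix. It is positive at Fuchsian points, and so everywhere. Write it as $e^\sigma$. By Theorem \ref{thm:FG}(3), $\sigma$ and the coordinates of $\Sigma\setminus c$ identify $\Hc(\Sigma)$ with $\af\times\operatorname{int}Y^+_{\{c\}}$. Other choices of first and last edge change the eigenbases by monomial matrices. Crossing in the other direction in addition replaces $\sigma$ by $\iota\sigma$. So every crossing contributes a good matrix, and $\rho(\delta)$ is conjugate to a finite product of good matrices.
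\end{proof}

\begin{lem}\label{lem:min}
The length of a filling system $\nu$ is constant on no segment of $\X(\Sigma)$. It has a unique minimum point, which lies in $\T(\Sigma)$. It is proper.
\end{lem}

\begin{proof}
By (1), a bound on $L(\nu)$ bounds the length of each closed loop. If $\Sigma$ is closed, this gives properness, since all traces are then bounded and $\Hc(\Sigma)$ is closed in the character variety.

Suppose that $L(\nu)$ is constant on a segment. By analyticity it is constant on the maximal interval containing that segment. For closed $\Sigma$ this contradicts properness. Otherwise the interval is a whole line. Every $L^k(\delta)$ is bounded and convex on it, hence constant. So the character is constant along the line. By irreducibility, the line lies in one fiber of $\X(\Sigma)\to\Hc(\Sigma)$, which is impossible.

Let $X$ minimize $L(\nu)$ on $\T(\Sigma)$; such a point exists by \cite{Ker}. Consider a tangent vector to $\X(\Sigma)$ at $X$, with cocycle $\kappa$. The derivative of $L(\delta)$ is $\tr(\h_\delta\kappa(\delta))$, where $\h_\delta$ is $\h$ written in the eigenbasis of $\delta$. As $\h_\delta$ lies in the image of $\mathfrak{sl}_2$, only the $\mathfrak{sl}_2$-component $\kappa_0$ of $\kappa$ contributes.

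Now let $\gamma$ be peripheral, with nilpotent logarithm $A$. Since the framing varies smoothly, $\kappa(\gamma)$ preserves the flag of $\gamma$ after we subtract a coboundary. Hence $\tr(A\kappa_0(\gamma))=\tr(A\kappa(\gamma))=0$. This says that $\kappa_0$ is tangent to $\T(\Sigma)$. So $X$ is a critical point of $L(\nu)$ on all of $\X(\Sigma)$. By convexity it is a minimum point, and it is unique by the previous paragraph. Finally, a convex function on a vector space with a unique minimum point is proper.
\end{proof}

In particular, (2) holds.

\begin{proof}[Proof of (3)]
The set of $y\in\R^\Gamma$ with $y>L_X|_\Gamma$ for some $X\in\T(\Sigma)$ is open. It is convex by Lemma \ref{lem:convex} for $n=2$. Suppose that it does not contain $L_\rho|_\Gamma$. A separating hyperplane then gives a non-zero, non-negative combination $\nu$ of curves in $\Gamma$ with $L_\rho(\nu)\le\inf_XL_X(\nu)$.

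Each connected component of the support of $\nu$ is either a simple curve or a system $\nu_i$ that fills a subsurface $\Sigma_i$. Pinching the simple components and the boundaries of the $\Sigma_i$ shows that
\[L_\rho(\nu)\le\sum_i\min_{\T(\Sigma_i)}L(\nu_i).\]
By Lemma \ref{lem:min}, there are no simple components, and $\rho$ restricts to a point of $\T(\Sigma_i)$ for each $i$. The boundary curves of $\Sigma_i$ are then unipotent, hence peripheral in $\Sigma$. So $\Sigma_i=\Sigma$ and $\rho\in\T(\Sigma)$, a contradiction.

This produces $X$. By convexity, and since $\ell_d(X)=0$, the vector $X-\rho$ has the stated derivatives.
\end{proof}

\begin{proof}[Proof of (4)]
Suppose $\rho\ne X$, and let $\rho'$ be their midpoint. By Lemmas \ref{lem:convex} and \ref{lem:min}, we have $L_{\rho'}\le L_X$, with strict inequality on a filling system. Apply (3) to an increasing sequence of finite sets, and use (2) to pass to a limit. This gives $X'\in\T(\Sigma)$ with $L_{X'}\le L_{\rho'}$; if $\rho'\in\T(\Sigma)$, take $X'=\rho'$. Then $X'\ne X$ and $L_{X'}\le L_X$. This contradicts Thurston's theorem that, of two distinct finite area hyperbolic structures, each gives some curve a greater length than the other does \cite[Theorem 3.1]{Thu}.
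\end{proof}

\end{document}
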